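\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\swapnumbers
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Ch}{\widehat{\mathbb C}}
\newcommand{\sm}{\setminus}
\newcommand{\ovl}{\overline}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}

\title[Wandering Continua and Local Connectivity]
{Polynomial Julia Sets:\\ Wandering Continua, Accessibility,\\ and Local Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a connected polynomial Julia set is locally connected if and only if it contains no wandering continuum. This was known for polynomials without irrationally indifferent cycles. We allow Cremer points and Siegel disks, with no condition on the degree, the rotation numbers or the critical orbits.

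It follows that the Julia set is locally connected as soon as each of its points is the landing point of an external ray, and that otherwise it contains a continuum on which no ray lands. This is the dynamical counterpart of a criterion of Rempe and Schleicher for the Mandelbrot set.
\end{abstract}

\maketitle

\section{Julia Sets and Wandering Continua}
\label{Sec:Intro}

Let $P$ be a monic polynomial of degree $d\ge2$ whose filled Julia set $K$ is connected, and let $J=\partial K$. The B\"ottcher map $\psi\colon\C\sm\ovl\D\to\C\sm K$ conjugates $z\mapsto z^d$ to $P$, and the images of radial lines are the \emph{external rays}. A point of $J$ is \emph{accessible} if some ray lands at it. By Carath\'eodory's theorem, $J$ is locally connected exactly when $\psi$ extends continuously to the unit circle. In that case all points of $J$ are accessible.

Local connectivity can fail. The classical examples are of two kinds: certain infinitely renormalizable polynomials, and polynomials with a Cremer point or with a Siegel disk whose boundary contains no critical point; see \cite{M2}. One would like to have a single dynamical obstruction that accounts for every failure.

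In this article, a \emph{continuum} is a compact connected set with more than one point. A continuum $C\subset J$ is \emph{wandering} if the sets $P^n(C)$, $n\ge0$, are pairwise disjoint. For polynomials \emph{without irrationally indifferent cycles}, it is known that $J$ is locally connected if and only if there is no wandering continuum. This is due to Levin \cite{L} for the maps $z^d+c$, and to Blokh and Levin \cite{BL} and Kiwi \cite{K3} in general. To our knowledge, it has remained open whether the hypothesis on cycles is needed. We show that it is not.

\begin{theorem}[Local Connectivity and Wandering Continua]
\label{Thm:Main}
A connected polynomial Julia set is locally connected if and only if it contains no wandering continuum.
\end{theorem}

Our starting point is an observation of Rempe and Schleicher \cite{RS} about parameter space. They cut the Mandelbrot set by \emph{separation lines}, which pass through hyperbolic components, and study the \emph{fibers} that cannot be cut further. A fiber meets only finitely many rays, and it is either a point or uncountable. Hence the Mandelbrot set is locally connected as soon as all its boundary points are accessible. They also point out that this implication is false for general compact sets.

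We carry this reasoning over to the dynamical plane, where fibers were introduced by Schleicher \cite{S}. The count of rays works for wandering continua, by an argument of Kiwi \cite{K2}. It breaks down at Cremer points and Siegel disks, whose fibers may be associated with uncountably many rays; compare \cite{BCO}. The main work is therefore to construct separation lines through Siegel disks, about whose boundaries nothing is assumed. As in \cite{RS}, we let the lines run through stable components, here through chains of preimages of the disk, and we use Baire's theorem to control accumulation sets.

\subsection*{Structure of the article}
Section~\ref{Sec:Statements} contains the accessibility criterion, the two structural results behind Theorem~\ref{Thm:Main}, and the statements that we quote from the literature. All proofs are given in Section~\ref{Sec:Proofs}.

\section{Accessibility and Separation Lines}
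\label{Sec:Statements}

\subsection*{Landing of rays and local connectivity}
The criterion of Rempe and Schleicher holds for every polynomial Julia set, in a stronger form.

\begin{theorem}[Accessibility Implies Local Connectivity]
\label{Thm:Access}
The following are equivalent.
\begin{enumerate}
\item $J$ is locally connected.
\item Every point of $J$ is accessible.
\item Every continuum in $J$ contains an accessible point.
\end{enumerate}
\end{theorem}

\begin{corollary}[Cremer Polynomials]
\label{Cor:Cremer}
If $P$ has a Cremer point, then $J$ contains a wandering continuum none of whose points is accessible.
\end{corollary}

\begin{remark}
Kiwi \cite{K1} showed that there is an inaccessible \emph{critical} point when the Cremer point is approximated by small cycles. We need no such hypothesis, but we do not locate the inaccessible points. We also do not decide whether the landing of all rays implies local connectivity.
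\end{remark}

\subsection*{Polynomials without wandering continua}
The first structural result says that, in the absence of wandering continua, $J$ has no room for uncountably many disjoint continua.

\begin{theorem}[A Countable Set Meeting All Continua]
\label{Thm:Countable}
Suppose that $P$ has no wandering continuum. Then there is a countable set that meets every continuum in $J$. Moreover, no iterate of $P$ has a wandering continuum.
\end{theorem}

The second provides separation lines. Let $S\subset J$ be the set of points that are eventually mapped to a periodic point or to the boundary of a Siegel disk.

\begin{definition}[Legs and Wedges]
Let $\Omega$ be a periodic bounded Fatou component that is a Jordan domain. A \emph{leg} of $\Omega$ is an arc from a \emph{base point} on $\partial\Omega$ to $\infty$ that consists of an arc in $K$ (possibly a single point) followed by an external ray, meets $\ovl\Omega$ only in the base point, and meets $J$ only in points of $S$.

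Given $k\ge2$ pairwise disjoint legs, the complement of $\ovl\Omega$ and the legs has $k$ components, which we call \emph{wedges}.
\end{definition}

Two disjoint legs, joined through $\Omega$, form a separation line. The closures of their two wedges meet exactly in the legs, and neither closure contains $\partial\Omega$.

\begin{theorem}[Separation Lines through Siegel Disks]
\label{Thm:Siegel}
Suppose that $P$ has no wandering continuum. Then $P$ has no Cremer point. Every Siegel disk is a Jordan domain, and has pairwise disjoint legs whose base points are dense in its boundary.
\end{theorem}

\subsection*{Results that we use}
We use freely the following facts from \cite{M1}. Every bounded Fatou component is eventually periodic. There are only finitely many Cremer points and periodic Fatou components. A periodic ray lands at a repelling or parabolic point. Conversely, at each repelling or parabolic periodic point $y$ there land at least one and at most finitely many rays, all periodic. These rays and $y$ cut the plane into the \emph{sectors at $y$}.

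For prime ends we refer to \cite{Po}. We use boundary bumping \cite{N} without comment; in particular, every point of a continuum lies in arbitrarily small subcontinua. A compact set is \emph{full} if its complement is connected. In addition we need five theorems.

\begin{enumerate}
\item[(A)] (Goldberg and Milnor \cite[Theorem 3.3]{GM}.) Let $Q$ be an iterate of $P$ that fixes every Cremer point and every periodic Fatou component. The rays fixed by $Q$ and their landing points cut the plane into \emph{basic regions}. Each basic region contains at most one object among the Cremer points and the periodic bounded Fatou components.

\item[(B)] (Roesch and Yin \cite{RY}.) Every bounded attracting or parabolic Fatou component of a polynomial is a Jordan domain.

\item[(C)] (P\'erez-Marco \cite[Theorems 1 and 2]{PM}.) Let $\alpha$ be an irrationally indifferent fixed point of $Q$. Let $U\ni\alpha$ be a smooth Jordan domain such that $Q$ and its local inverse are univalent near $\ovl U$. Then there is a full continuum $H\subset\ovl U$ with $\alpha\in H$, $H\cap\partial U\neq\emptyset$ and $Q(H)=H$. The map $Q$ acts on the prime ends of $\Ch\sm H$ as an analytic circle diffeomorphism with irrational rotation number. By Denjoy's theorem, all orbits of this action are dense.

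\item[(D)] (Blokh, Fokkink, Mayer, Oversteegen and Tymchatyn \cite[Section 7.5]{BFMOT}.) Let $Q$ be a polynomial with connected Julia set, and let $Y$ be a full continuum in its Julia set with $Q(Y)\subset Y$. Then $Y$ contains a fixed Cremer point, or a repelling or parabolic fixed point whose rays are not fixed by $Q$.

\item[(E)] (Brouwer; see \cite[Proposition 1.3]{F}.) Let $h$ be an orientation-preserving homeomorphism of the plane without fixed points. If $D$ is an open topological disk with $h(D)\cap D=\emptyset$, then $h^k(D)\cap D=\emptyset$ for all $k\ge1$.
\end{enumerate}

\section{Proofs}
\label{Sec:Proofs}

If $E\subset K$ is compact, then the bounded components of $\C\sm E$ lie in the interior of $K$. In particular, a continuum in $J$ that is not full contains the boundary of a bounded Fatou component. The following consequence will be used many times. We allow the two ends of a crosscut to coincide.

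\begin{lemma}[Crosscuts]
\label{Lem:Crosscut}
Let $\gamma$ be a crosscut of a bounded Fatou component $\Omega$, and let $E\subset K\sm\Omega$ be a compact connected set containing the endpoints of $\gamma$. Then one of the two components of $\Omega\sm\gamma$ has its boundary in $\gamma\cup E$.
\end{lemma}

\begin{proof}
The component of $\Ch\sm E$ containing $\Omega$ is simply connected. So $\gamma$ divides it into two domains, each containing one component of $\Omega\sm\gamma$. One of the two domains is bounded and hence disjoint from $J$. Points of $J$ in its closure therefore belong to $E$.
\end{proof}

We note three special cases.
\begin{enumerate}
\item[(a)] Distinct radii of a Riemann map of $\Omega$ cannot land at the same point, since the map would then be constant on an arc of the circle. So $\Omega$ is a Jordan domain whenever $\partial\Omega$ is locally connected. In particular, preimage components of a Jordan Fatou component are Jordan domains.
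\item[(b)] If $\Omega$ is a Jordan domain and $E$ contains two points of $\partial\Omega$, then $E$ contains one of the two arcs of $\partial\Omega$ between them.
\item[(c)] The closures of two distinct Jordan Fatou components have at most one point in common. (Otherwise apply (b) to one of them, with $E$ a closed crosscut of the other.)
\end{enumerate}

\begin{lemma}[Invariant Continua]
\label{Lem:Invariant}
Suppose that $P$ has no Cremer point. Let $Q$ be an iterate of $P$, and let $Y\subset J$ be a continuum with $Q(Y)\subset Y$. Then at least one of the following holds.
\begin{enumerate}
\item[(i)] $Y$ contains the boundary of a periodic bounded Fatou component.
\item[(ii)] $Q$ has a fixed point $y\in Y$ whose rays are not fixed by $Q$, and $Y$ meets two different sectors at $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Y$ is not full, it contains the boundary of a bounded Fatou component, and (i) follows by iterating. Otherwise (D) provides $y$. Near $y$, the map $Q$ permutes the sectors and fixes none of them. Since $Y\sm\{y\}$ accumulates at $y$ and $Q(Y)\subset Y$, we obtain (ii).
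\end{proof}

The lifting device in the next proof is taken from Brown's proof of the Cartwright--Littlewood theorem \cite{Br}.

\begin{proof}[Proof of Theorem~\ref{Thm:Countable}]
\emph{(A countable set meeting all continua.)}
Choose one boundary point of each periodic bounded Fatou component. Let $Z\subset J$ consist of the grand orbits of these points, of the critical points in $J$, and of the periodic points in $J$. This set is countable and completely invariant, and it meets the boundary of every bounded Fatou component.

Every continuum $Y\subset J\sm Z$ is therefore full, and so are its images. These images contain no critical value of any iterate, so they have Jordan neighborhoods with the same property. Hence every iterate of $P$ is univalent on a Jordan neighborhood of $Y$.

Suppose that there is a continuum $C\subset J\sm Z$. Call two points of $J\sm Z$ equivalent if they are equal or lie in a common continuum in $J\sm Z$. Then $P$ maps classes into classes. Since $C$ is not wandering, some image of $C$ lies in a periodic class $W$. Let $m$ be its exact period and put $Q=P^m$. The map $Q\colon W\to W$ is injective and has no fixed point. Choose a continuum $B\subset W$ so small that $Q(B)\cap B=\emptyset$.

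We claim that $Q^k(B)\cap B=\emptyset$ for every $k\ge1$. Fix $k$, and choose continua $Y,Y'\subset W$ with
\[
B\cup Q(B)\cup\dots\cup Q^k(B)\subset Y,\qquad Y\cup Q(Y)\subset Y'.
\]
By the Schoenflies theorem, there is an orientation-preserving homeomorphism $h$ of the plane that agrees with $Q$ near $Y'$. Let $G$ be the component of $\C\sm\operatorname{Fix}(h)$ containing $Y'$. The map $h$ permutes these components and $h(Y)\subset G$, so $h(G)=G$.

The universal cover $\widetilde G$ is homeomorphic to the plane. As $Y'$ is full, the covering has a section $s$ over a Jordan neighborhood of $Y'$. As $Y$ is connected, $h$ has a lift $\tilde h$ with $\tilde h\circ s=s\circ Q$ on $Y$. This lift has no fixed point. Since $B$ is full and disjoint from $Q(B)$, the set $s(B)$ has a disk neighborhood that is disjoint from its image under $\tilde h$. By (E), the sets $s(B)$ and $\tilde h^k(s(B))=s(Q^k(B))$ are disjoint. This proves the claim.

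Because $Q$ is injective on $W$, all the sets $Q^k(B)$ are pairwise disjoint. Moreover, $P^i(B)$ and $P^j(B)$ lie in different classes unless $i\equiv j\pmod m$. So $B$ is wandering for $P$, a contradiction. Thus $Z$ meets every continuum in $J$.

Now suppose that $C$ is a wandering continuum for some iterate $Q$. It contains no preperiodic point. Add to each $Q^n(C)$ its bounded complementary components. These are Fatou components with boundary in $Q^n(C)$, so the resulting full continua are still pairwise disjoint. From some index $n_0$ on they contain no critical value of $Q$, so $Q$ is injective on $Q^n(C)$ for $n\ge n_0$.

If $z,z'\in C$ and $Q^a(z)=Q^b(z')$, then $a=b$, and hence $Q^{n_0}(z)=Q^{n_0}(z')$. So each grand orbit of $Q$ meets $C$ in a finite set. The points of $Z$ that are not preperiodic form finitely many such grand orbits. Thus $C\cap Z$ is finite, and a small subcontinuum of $C$ avoids $Z$. This is impossible by the first part.
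\end{proof}

In Lemmas~\ref{Lem:Jordan}--\ref{Lem:Chain} we assume that $P$ has no wandering continuum, and $Q$ denotes an iterate as in (A). The first lemma uses Rogers's dichotomy for the impressions of a Siegel disk \cite{Ro}; we include the argument.

\begin{lemma}[Siegel Disks Are Jordan Domains]
\label{Lem:Jordan}
Every Siegel disk $\Delta$ is a Jordan domain.
\end{lemma}

\begin{proof}
Let $\varphi\colon\D\to\Delta$ be conformal with $Q(\varphi(w))=\varphi(\lambda w)$. For $|t|=1$, let $I(t)$ be the impression of $t$, so that $Q(I(t))=I(\lambda t)$. Impressions depend upper semicontinuously on $t$. Almost every radius lands, and by (a) the landing points are distinct. Lemma~\ref{Lem:Crosscut} gives:
\begin{enumerate}
\item[($*$)] a continuum in $J$ that contains the landing points of two radii contains $I(t)$ for all $t$ in some open arc.
\end{enumerate}

If all impressions are points, we are done by (a). Suppose that one is not. It is not wandering for $Q$. So there is $\mu=\lambda^k$, with $k\ge1$, such that $I(t)\cap I(\mu t)\ne\emptyset$ for some $t$. The set of such $t$ is closed and forward invariant under multiplication by $\lambda$, so it is the whole circle.

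Choose $t$ whose radius lands. By ($*$), the continuum $I(t)\cup I(\mu t)$ contains infinitely many landing points, so one of these two impressions contains at least two. By ($*$) again, there are $u$ and an open arc $T$ with $I(us)\subset I(u)$ for all $s\in T$. Applying $Q^n$ gives $I(\lambda^nus)\subset I(\lambda^nu)$. By induction,
\[
I(\lambda^{n_1+\dots+n_j}us)\subset I(u)
\qquad\text{whenever } \lambda^{n_1},\dots,\lambda^{n_j},s\in T \text{ and } n_i\ge1.
\]
For large $j$, the points $\lambda^{n_1+\dots+n_j}us$ cover the circle. Hence $I(u)=\partial\Delta$. By invariance and semicontinuity, every impression equals $\partial\Delta$.

Through each landing point choose a continuum in $\partial\Delta$ of diameter less than $\frac12\diam\partial\Delta$. If two of them met, their union would contain $\partial\Delta$ by ($*$), which is impossible. So $J$ contains uncountably many disjoint continua, contrary to Theorem~\ref{Thm:Countable}.
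\end{proof}

In particular, $\varphi$ extends to the boundary, and $Q|\partial\Delta$ is conjugate to an irrational rotation. The next proof rests on P\'erez-Marco's observation that every impression of a hedgehog reaches its center.

\begin{lemma}[Hedgehogs]
\label{Lem:Hedgehog}
There is no Cremer point, and the boundary of every Siegel disk contains a critical point of $Q$.
\end{lemma}

\begin{proof}
Suppose that $X$ is a Cremer point, or the closure of a Siegel disk $\Delta$ with no critical point of $Q$ on its boundary. Then $Q$ is univalent near $X$, and $X$ lies in a basic region. Apply (C) to a small neighborhood $U$ of $X$ whose closure lies in this region. We obtain a full continuum $H\subset K$ with $H\not\subset X$. We have $X\subset H$, because in the Siegel case $H$ meets, and therefore contains, every invariant circle of $\Delta$.

The continuum $\partial H$ is invariant and lies in $J$. Otherwise it would meet a periodic bounded Fatou component. By (A) this could only be $\Delta$, which lies in the interior of $H$.

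The prime ends of $\Ch\sm H$ whose impressions meet $X$ form a nonempty closed invariant set. By (C), \emph{every} impression meets $X$.

Choose $x\in\partial H\sm X$ that is accessible from $\Ch\sm H$, and a continuum $C\subset\partial H\sm X$ containing $x$. All images $Q^n(C)$ avoid $X$. By Theorem~\ref{Thm:Countable}, two of them, say $Q^a(C)$ and $Q^b(C)$ with $a\neq b$, intersect. Let $E$ be their union.

An access to $x$ is mapped by $Q^a$ and $Q^b$ to accesses that represent two different prime ends. Join these by a crosscut $\gamma$ of $\Ch\sm H$. Its endpoints lie in $E$, so its two sides belong to different components of $\Ch\sm(E\cup\gamma)$. The connected set $X$ avoids $E\cup\gamma$, and hence misses the closure of one side. The impressions of the prime ends on that side do not meet $X$, a contradiction.
\end{proof}

Now let $\Delta$ be a Siegel disk and $c\in\partial\Delta$ a critical point of $Q$. We build a \emph{bubble chain}, a device familiar from \cite{Pe,YZ}. Put $\Delta_0=\Delta$ and $r_1=c$. Since $Q$ is injective on $\Delta$, there is a component $\Delta_1\ne\Delta$ of $Q^{-1}(\Delta)$ with $c\in\partial\Delta_1$. Inductively, choose $r_{k+1}\in\partial\Delta_k$ with $Q(r_{k+1})=r_k$, and a component $\Delta_{k+1}$ of $Q^{-1}(\Delta_k)$ with $r_{k+1}\in\partial\Delta_{k+1}$.

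The $\Delta_k$ are distinct Jordan domains, and their closures contain no periodic point. The points $r_k$ are distinct because $c$ is not periodic. By (c), $\ovl\Delta_{k-1}\cap\ovl\Delta_k=\{r_k\}$. We record two further properties.
\begin{enumerate}
\item[(d)] If $j\ge i+2$, then $\ovl\Delta_i\cap\ovl\Delta_j=\emptyset$.
\item[(e)] If a continuum $E\subset J$ meets $\partial\Delta_i$ and $\partial\Delta_j$, then $r_k\in E$ for all $i<k<j$.
\end{enumerate}
To see this, fix $i<k<j$ and let $F$ be the union of the $\ovl\Delta_l$ with $i\le l\le j$ and $l\ne k$. This set contains $r_k$ and $r_{k+1}$, and it meets $\partial\Delta_k$ in a finite set by (c). By (b) it is disconnected, which gives (d). In the situation of (e), the set $E\cup F$ is connected. So it contains an arc of $\partial\Delta_k$ from $r_k$ to $r_{k+1}$. Since $E$ is closed, this arc lies in $E$.

The usual way to show that such a chain converges is to control the postcritical set. We have no such control, and argue topologically instead.

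\begin{lemma}[Bubble Chains Land]
\label{Lem:Chain}
The sets $\ovl\Delta_k$ converge to a point.
\end{lemma}

\begin{proof}
Let $W_n=\bigcup_{k\ge n}\ovl\Delta_k$ and $L=\bigcap_n\ovl{W_n}$. The set $L$ is compact and connected, it lies in $J$, and $Q(L)\subset L$. Suppose that $L$ is not a point, and apply Lemma~\ref{Lem:Invariant}.

The connected set $W_0\subset K$ contains no periodic point of $J$. It therefore lies in a single sector at each such point, which excludes (ii). It also lies in the basic region of $\Delta$. By (A), $L$ cannot contain the boundary of any other periodic bounded Fatou component. Hence
\begin{equation}
\label{Eq:Contains}
\partial\Delta\subset L.
\end{equation}

\textbf{Claim.} \emph{$\partial\Delta_k\subset L$ for every $k\ge1$.}

Suppose not, and choose $p\in\partial\Delta_k\sm L$ with $p\ne c$. A small disk around $p$ avoids $\ovl\Delta$, and avoids $W_n$ for large $n$. Let $\beta$ be a path that runs from $c$ through $\Delta_1,\dots,\Delta_k$ to $p$, then within this disk to a point outside $K$, and then in $\C\sm K$ to $\infty$. By (d), $\beta$ meets $\ovl\Delta$ only in its initial point and avoids $W_n$ for large $n$.

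Let $c'\in\partial\Delta$ be the point with $Q(c')=c$, and let $\beta'$ be a lift of $\beta$ under $Q$ that starts at $c'$. It has the same two properties, because $Q(\ovl\Delta)=\ovl\Delta$ and $Q(W_{n+1})=W_n$. Join $c$ to $c'$ by a crosscut $\gamma$ of $\Delta$. The closed set $\beta\cup\gamma\cup\beta'$ separates the two open arcs of $\partial\Delta\sm\{c,c'\}$ from each other. For large $n$ it avoids the connected set $W_n$. So $L$ misses one of the two arcs, contrary to \eqref{Eq:Contains}. This proves the claim.

Every disk centered on $L$ meets $\partial\Delta_k$ for infinitely many $k$, and these boundaries lie in $L$. By (e), a subcontinuum of $L$ with nonempty interior in $L$ thus contains $r_k$ for all large $k$. In particular, any two such subcontinua intersect.

Take two disjoint closed disks centered on $L$. For at least one of them, say $D$, every component of $L\cap D$ is nowhere dense in $L$. By Baire's theorem, uncountably many of these components meet the interior of $D$. Each of those is a continuum, by boundary bumping. This contradicts Theorem~\ref{Thm:Countable}.
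\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Siegel}]
\emph{(Separation lines through Siegel disks.)}
After Lemmas~\ref{Lem:Jordan} and \ref{Lem:Hedgehog}, it remains to construct the legs. The limit $y\in J$ of the chain is fixed by $Q$. It is repelling or parabolic, so a ray lands at $y$, and $y$ lies in no $\ovl\Delta_k$. For $k\ge1$, join $r_k$ to $r_{k+1}$ through $\Delta_k$. These arcs, the point $y$ and the ray form a leg $\beta_0$ with base point $c$.

Let $c_j\in\partial\Delta$ be the point with $Q^j(c_j)=c$, and let $\beta_j$ be a lift of $\beta_0$ under $Q^j$ that starts at $c_j$. Then $\beta_j$ is a leg, and the points $c_j$ are distinct and dense in $\partial\Delta$. If $\beta_i$ and $\beta_j$ met for some $i\ne j$, then their parts in $K$ would meet. The union of those parts would be a continuum in $K\sm\Delta$ that meets $\partial\Delta$ exactly in $c_i$ and $c_j$. This contradicts (b).
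\end{proof}

We can now show that failure of local connectivity produces a continuum that crosses no separation line, and that no such continuum can exist.

\begin{proof}[Proof of Theorem~\ref{Thm:Main}, first half]
\emph{(No wandering continuum implies local connectivity.)}
Suppose that $P$ has no wandering continuum. By Theorem~\ref{Thm:Siegel}, there is no Cremer point, and every Siegel disk has three disjoint legs. So does every periodic bounded attracting or parabolic component. Indeed, by (B) its first return map is conjugate on the boundary to a Blaschke product of degree at least two on the circle. The boundary thus contains infinitely many periodic points, and we may use rays landing at three of them.

Call a continuum $C\subset J$ a \emph{ray limit} if it is a Hausdorff limit of compact segments of external rays. Images of ray limits under $P$ are ray limits. If $J$ is not locally connected, then the maps $\vartheta\mapsto\psi(re^{i\vartheta})$ do not converge uniformly as $r\to1$. So there are ray segments of definite diameter that tend to $J$, and a ray limit exists. We show that there is none.

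A given landing ray contains only finitely many of the segments that approximate a ray limit. The remaining segments avoid both that ray and $K$. Passing to a subsequence, we find:
\begin{enumerate}
\item[($**$)] a ray limit lies in the closure of a single sector at each periodic point of $J$, and in the closure of a single wedge of any finite family of disjoint legs of a component.
\end{enumerate}

\emph{Step 1: no ray limit meets the boundary of a Siegel disk.}
Suppose that the ray limit $C$ contains $x\in\partial\Delta$, and let $Q$ be an iterate fixing $\Delta$. For $a\ne b$, the points $Q^a(x)$ and $Q^b(x)$ are distinct. Choose four disjoint legs whose base points differ from these two points and place them on opposite arcs. By ($**$), the sets $Q^a(C)$ and $Q^b(C)$ lie in the closures of opposite wedges, which are disjoint. So $C$ is wandering for $Q$, contrary to Theorem~\ref{Thm:Countable}.

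\emph{Step 2: no ray limit contains a periodic point.}
Suppose that the ray limit $C$ contains the periodic point $x$. Let $Q$ be an iterate that fixes $x$ and all rays landing at $x$. Each $Q^n(C)$ is a ray limit containing $x$. Hence the closure $Y$ of their union is a continuum with $Q(Y)\subset Y$.

Given a periodic bounded Fatou component $\Omega$, choose two disjoint legs that avoid $x$. Then $x$ lies in only one of the two closed wedges. By ($**$), this closed wedge contains $Y$, so $\partial\Omega\not\subset Y$. In the same way, at every periodic point $y\neq x$ of $J$, the set $Y$ meets only the sector containing $x$. Since the rays at $x$ are fixed, this contradicts Lemma~\ref{Lem:Invariant}.

\emph{Step 3: there is no ray limit.}
Let $C$ be a ray limit. By the first two steps, all its images avoid $S$. As $C$ is not wandering, $P^a(C)\cap P^{a+m}(C)\ne\emptyset$ for some $a\ge0$ and $m\ge1$. The set
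\[
W=\bigcup_{k\ge0}P^{a+km}(C)
\]
is then connected and forward invariant under $P^m$. It avoids all legs and all periodic points. So it lies in one closed wedge of each pair of disjoint legs, and in one sector at each periodic point of $J$. Its closure again contradicts Lemma~\ref{Lem:Invariant}.
\end{proof}

For the converse, and for the statements on accessibility, we need the finiteness of rays. It is known \cite{BL,K2}, and we give a version of Kiwi's argument for completeness.

\begin{lemma}[Finitely Many Rays]
\label{Lem:Finite}
A wandering continuum contains only finitely many accessible points. In particular, it has a subcontinuum with no accessible point.
\end{lemma}

\begin{proof}
Suppose that $C$ is wandering and has infinitely many accessible points. Let $E_n$ be the union of $P^n(C)$ and its bounded complementary components. These full continua are pairwise disjoint. Replacing $C$ by an image, we may assume that none contains a critical value. Then $P$ is univalent near $E_n$ and maps it onto $E_{n+1}$.

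Choose $k=d^2+2$ rays that land at distinct points of $C$, and let $X_n$ be the union of $E_n$ and the images of these rays under $P^n$. The sets $X_n$ are pairwise disjoint. Each cuts the plane into $k$ sectors, whose angular widths add up to $1$.

The map $P$ preserves the cyclic order of the rays. So a sector of $X_n$ of width $w$ corresponds to a sector of $X_{n+1}$ of width $dw\bmod1$. If the latter contains no critical value, then the inverse branch near $E_{n+1}$ extends over it, and its width is exactly $dw$.

Fix $\eps>0$ smaller than all widths of $X_0$, and let $N(n)$ be the number of \emph{narrow} sectors of $X_n$, those of width less than $\eps$. A sector that has just become narrow had width greater than $1/d$ one step earlier. It therefore contains a critical value, and $N(n+1)\le N(n)+d-1$.

The angles of the $X_n$ span pairwise disjoint polygons in the unit disk. Their areas tend to zero, so $N(n)\ge k-2=d^2$ for large $n$. Since $N(0)=0$, the sequence $N(n)$ reaches a new maximum at least $d$ times. Let $n_1,\dots,n_d$ be the first such times. Then $N(n_j)\le d(d-1)<k-1$. At time $n_j$, choose a sector $V_j$ that has just become narrow.

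No $X_{n_i}$ with $i\ne j$ lies in $V_j$, since it would then have $k-1$ narrow sectors. It follows that $V_1,\dots,V_d$ are pairwise disjoint. Each contains a critical value, but $P$ has at most $d-1$ of these in $\C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Access} and of the second half of Theorem~\ref{Thm:Main}]
\emph{(Accessibility and local connectivity.)}
Condition (1) implies (2) by Carath\'eodory's theorem, and (2) implies (3). By Lemma~\ref{Lem:Finite}, (3) implies that there is no wandering continuum. By the first half of Theorem~\ref{Thm:Main}, this in turn implies (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Cor:Cremer}]
\emph{(Cremer polynomials.)}
By Theorem~\ref{Thm:Siegel} there is a wandering continuum. The subcontinuum provided by Lemma~\ref{Lem:Finite} is also wandering.
\end{proof}

\end{document}
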